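\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\def\oo{\otimes}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[Weights and free loop spaces]
{Weights and the growth of free loop space homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a finite, simply connected, rationally hyperbolic complex
which is formal, or more generally has positive weights. We use the
weight grading on the Hochschild complex to show that the integral
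homology of the free loop space of $X$ has a positive exponential growth
rate, at least that of the rational homotopy groups of $X$. For every
bumpy metric on a closed manifold of this kind, the number of closed
geodesics therefore has a positive exponential growth rate, as Gromov
predicted. This applies to all simply connected, rationally hyperbolic,
compact K\"ahler manifolds.
\end{abstract}
\maketitle

The minimal model of a formal space has a second grading, by
\emph{weights}. So does the Hochschild complex which computes the
cohomology of its free loop space. The purpose of this note is to extract
from this grading a lower bound for that cohomology.

Let $X$ be a finite simply connected complex, with free loop space $LX$.
Write $\nu_n(LX)$ for the least number of generators of $H_n(LX;\Z)$, and
set
\[
\alpha(X)=\limsup\nolimits_n\ \tfrac1n\log\max\{1,\dim\pi_n(X)\oo\Q\}.
\]
One calls $X$ \emph{rationally hyperbolic} if $\pi_*(X)\oo\Q$ is infinite
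dimensional. By \cite{FH}, \cite[\S33]{FHT}, this happens exactly when
$\alpha(X)>0$. Our main result, Theorem \ref{thm:main}, says that
\[
\limsup\nolimits_n\ \tfrac1n\log\nu_n(LX)\ \ge\ \alpha(X)
\]
whenever $X$ is rationally hyperbolic and has positive weights. Formal
spaces and coformal spaces both have positive weights.

The motivation comes from geometry. Gromov \cite{Gr} bounded the number
of closed geodesics of a bumpy metric on a simply connected manifold $M$
from below by the homology of $LM$, and predicted exponential growth for
most $M$. Vigu\'e-Poirrier \cite{VP} conjectured that the rational Betti
numbers of $LX$ grow exponentially whenever $X$ is rationally hyperbolic.
She proved this for wedges of spheres and for manifolds of category two.
Lambrechts \cite{La1,La2} treated connected sums and coformal spaces.
Further cases, obtained from inert elements and inert cell attachments,
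are due to F\'elix, Halperin and Thomas \cite{FHT3} and to Huang and
Theriault \cite{HT}. By dynamical methods, Contreras \cite{Co} obtained
exponential growth of closed geodesics for a $C^2$-open and dense set of
metrics; this does not cover every bumpy metric. To our knowledge,
Gromov's problem was open for formal manifolds, and even for K\"ahler
manifolds. Theorem \ref{thm:geodesics} settles it for these manifolds, in
the sense that the exponential growth rate is positive.

This is less than Vigu\'e-Poirrier's conjecture, in three respects. We
assume positive weights, we use integer coefficients, and our estimate
holds in infinitely many degrees rather than in all large degrees. We
remove the last two restrictions for formal spaces whose Poincar\'e
polynomial is not a product of cyclotomic polynomials; see Proposition
\ref{prop:rational}.

Gradings on the Hochschild complex are also used by Haesemeyer and Weibel \cite{HW}, who
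build on \cite{DW}. They turn a grading on an algebra into an action of
Witt vectors on its Hochschild homology, in which the Teichm\"uller
element $[r]$ multiplies weight $w$ by $r^w$. Here we twist the
Hochschild complex by $[\zeta]$, where $\zeta$ is a primitive $p$th root
of unity. In characteristic~$0$, the twist isolates the generators whose
weight is a multiple of $p$. In characteristic~$p$ it disappears.
Comparing the two gives an inequality in the spirit of Smith theory.

Twisted Hochschild homology is introduced in Section \ref{sec:HH}. It is
computed in characteristic~$0$ in Section \ref{sec:zero}, and compared
with $H^*(LX;\F_p)$ in Section \ref{sec:p}. In Section \ref{sec:weights}
we find many homotopy classes whose weight has a large prime factor. The
main theorem is proved in Section \ref{sec:main} and applied to geodesics
in Section \ref{sec:geod}. Section \ref{sec:rational}, on rational
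coefficients, can be read separately. The Appendix shows that a rational
model is also a model modulo almost every prime.

\section{Twisted Hochschild homology}\label{sec:HH}

Our dg algebras have a cohomological \emph{degree}, and a second grading
called the \emph{weight}. The differential preserves weights, and weights
play no part in signs. We call such an algebra $A$ over a commutative
ring $k$ \emph{admissible} if $A=k\oplus\bar A$, where $\bar A$ is a dg
ideal lying in degrees $\ge2$ and weights $\ge1$, whose bigraded pieces
are free $k$-modules, and which has finite rank in each degree.

Let $B(A)=\bigoplus_{s\ge0}\bar A[1]^{\oo s}$ be the bar construction.
The word $[a_1|\cdots|a_s]$ has degree $\sum(|a_i|-1)\ge s$. For each
unit $r$ of $k$, let $[r]$ be the automorphism of $A$ which is
multiplication by $r^w$ in weight $w$.

\begin{defn}
Let $C(A,r)=A\oo B(A)$ be the normalized Hochschild complex of $A$, with
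coefficients in the bimodule $A$ whose left action is twisted by $[r]$.
Its differential is the usual one, except that the last face is
\[
a_0[a_1|\cdots|a_s]\ \mapsto\ \pm\,[r](a_s)\,a_0\,[a_1|\cdots|a_{s-1}].
\]
We write $HH^n(A,r)$ for its cohomology in total degree $n$. For $r=1$
this is ordinary Hochschild homology, indexed cohomologically.
\end{defn}

The complex $C(A,r)$ is free of finite rank in each degree, and it is
compatible with change of the ring $k$.

\begin{lem}\label{lem:basic}
Let $A$ be admissible over a field.

\noindent a) A weight-preserving quasi-isomorphism $A\to A'$ of
admissible algebras induces quasi-isomorphisms $B(A)\to B(A')$ and
$C(A,r)\to C(A',r)$.

\noindent b) The dimension of $H^n(B(A))$ is at most that of the degree
$n$ part of $\bigoplus_s H(\bar A)[1]^{\oo s}$.

\noindent c) If $A$ is graded-commutative, then $H^n(A)$ is a summand of
$HH^n(A,1)$.
\end{lem}

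\begin{proof}
The filtration by the length $s$ is finite in each degree. Its spectral
sequence gives (a) and (b). If $A$ is graded-commutative, the two faces
of $a_0[a_1]$ cancel. The projection onto the words of length~$0$ is then
a chain map, which splits the inclusion $A\subset C(A,1)$.
\end{proof}

\begin{prop}\label{prop:semicont}
Let $A$ be admissible over $\Z_{(p)}$, and let $\zeta$ be a primitive
$p$th root of unity. Then for all $n$,
\[
\dim_{\Q(\zeta)} HH^n(A\oo\Q(\zeta),\zeta)\ \le\
\dim_{\F_p} HH^n(A\oo\F_p,1).
\]
\end{prop}

\begin{proof}
The ring $O=\Z_{(p)}[\zeta]$ is a discrete valuation ring with residue
field $\F_p$, and $\zeta$ reduces to $1$. So $C(A\oo O,\zeta)$ is a
complex of finite free $O$-modules with generic fiber
$C(A\oo\Q(\zeta),\zeta)$ and special fiber $C(A\oo\F_p,1)$. The rank of
each differential can only drop on passing to the special fiber.
\end{proof}

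\section{Fixed points in characteristic $0$}\label{sec:zero}

In this section we compute the left side of Proposition
\ref{prop:semicont} for a minimal Sullivan algebra $(\Lambda V,d)$ over
$\Q$. Thus $\Lambda V$ is the free graded-commutative algebra on $V$, and
$dV\subseteq\Lambda^{\ge2}V$. We always assume that $V$ lies in degrees
$\ge2$ and is finite dimensional in each degree. The minimal model of a
finite simply connected complex $X$ is of this form, with $V^n$ dual to
$\pi_n(X)\oo\Q$.

\begin{defn}[see \cite{BMSS}]
We say that $X$ has \emph{positive weights} if its minimal model has a
decomposition $V^n=\bigoplus_{w\ge1}V^n_w$ for which $d$ preserves the
weight. In this case $\Lambda V$ is admissible.
\end{defn}

\begin{ex}
If $X$ is formal, its minimal model is the bigraded model of $H^*(X;\Q)$,
in which $d$ reduces the lower degree by one \cite[\S3]{HS}. We may take
the weight to be the sum of the degree and the lower degree. If $X$ is
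coformal, so that $d$ is quadratic, we may give $V^n$ the weight $n-1$.
\end{ex}

Fix positive weights and a prime $p$. Let $V^{(p)}$ be the sum of the
$V_w^n$ with $p\mid w$. If the weight of a generator $v$ is prime to $p$,
then every monomial in $dv$ contains a generator whose weight is prime to
$p$. These generators therefore span a dg ideal. The quotient by this
ideal is a minimal Sullivan algebra $\Lambda V^{(p)}$ with positive
weights.

The next result is an algebraic version of the calculation, by Grove,
Halperin and Vigu\'e-Poirrier \cite{GHV}, of the space of paths twisted
by a map of finite order.

\begin{prop}\label{prop:fixed}
Over $\Q(\zeta)$, the quotient map induces isomorphisms
$HH^n(\Lambda V,\zeta)\cong HH^n(\Lambda V^{(p)},1)$. Hence
\[
\dim_\Q H^n(\Lambda V^{(p)})\ \le\
\dim_{\Q(\zeta)}HH^n(\Lambda V\oo\Q(\zeta),\zeta).
\]
\end{prop}

\begin{proof}
Since $[\zeta]$ is the identity on $\Lambda V^{(p)}$, we have a chain map
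from $C(\Lambda V,\zeta)$ to $C(\Lambda V^{(p)},1)$. Filter both sides by
the total number of generators in a word. This filtration is finite in
each degree. The Hochschild faces preserve the number of generators and
$d$ increases it, so we may assume that $d=0$.

Let $\bar V=V[1]$. As a bimodule over itself, $\Lambda V$ now has the
Koszul resolution $\Lambda V\oo\Lambda V\oo\Lambda\bar V$, with
differential $\bar v\mapsto v\oo1-1\oo v$. This resolution is natural in
$V$. It shows that $HH^*(\Lambda V,\zeta)$ is the cohomology of
\[
\Lambda V\oo\Lambda\bar V,\qquad
\bar v\mapsto\pm(\zeta^w-1)\,v\quad\text{for $v$ of weight $w$}.
\]
If $p\nmid w$, then $\zeta^w\ne1$, and the tensor factor
$\Lambda(v,\bar v)$ is contractible. The other factors make up
$\Lambda V^{(p)}\oo\Lambda\bar V^{(p)}$, with zero differential, and this
computes $HH^*(\Lambda V^{(p)},1)$. The inequality follows from Lemma
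\ref{lem:basic}(c).
\end{proof}

We will also use the standard computation of the bar construction of a
minimal algebra \cite[\S\S16, 19]{FHT}, which respects weights:
\begin{equation}\label{eq:bar}
H^*(B(\Lambda V))\cong\Lambda\bar V,\qquad \bar V^{n-1}_w=V^n_w.
\end{equation}

\section{Free loops in characteristic $p$}\label{sec:p}

From here through Section \ref{sec:main}, $X$ is a finite simply
connected complex of dimension at most $m$, where $m\ge2$. We fix
positive weights on its minimal model $\Lambda V$.

We first replace $\Lambda V$ by a finite dimensional algebra. Choose a
weight-graded complement to the cocycles in $(\Lambda V)^m$, and let $I$
be the sum of this complement and $(\Lambda V)^{>m}$. Then $I$ is a dg
ideal, and it is acyclic because $H^{>m}(X;\Q)=0$. So $A=\Lambda V/I$ is
a finite dimensional admissible algebra, quasi-isomorphic to $\Lambda V$.

\begin{lem}\label{lem:compare}
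We have $\alpha(X)<\infty$. There is a constant $K$ such that every
nonzero element of $\Lambda V$ of degree $n$ and weight $w$ satisfies
$n/K\le w\le Kn$.
\end{lem}

\begin{proof}
By \eqref{eq:bar} and Lemma \ref{lem:basic}(a), $V^n_w$ is a subquotient
of $B(A)^{n-1}_w$. Since $\bar A$ is finite dimensional, this gives an
exponential bound on $\dim V^n$. Let $e$ be an upper bound for the
weights in $A$. A word of length $s\ge1$ in $B(A)$ has degree between $s$
and $(m-1)s$, and weight between $s$ and $es$. So $K=\max\{m,e\}$ works
for generators, and hence for their products.
\end{proof}

Choose a homogeneous basis of $A$ containing $1$. For suitable $N$, the
structure constants lie in $\Z[1/N]$, and they define an admissible
$\Z[1/N]$-algebra $A_N$. By Lemma \ref{lem:spread}, we may choose $N$ so
that, for all $p\nmid N$, the dg algebra $A_N\oo\F_p$ is quasi-isomorphic
to the singular cochain algebra $C^*(X;\F_p)$.

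Jones \cite{Jo} proved that, for simply connected $X$ and a field $k$,
the Hochschild homology of $C^*(X;k)$ is $H^*(LX;k)$. Thus
\[
H^n(LX;\F_p)\cong HH^n(A_N\oo\F_p,1)\qquad\text{for } p\nmid N.
\]
On the other hand, over $\Q(\zeta)$ we have
$HH^n(A,\zeta)\cong HH^n(\Lambda V,\zeta)$ by Lemma \ref{lem:basic}(a).
Together with Propositions \ref{prop:semicont} and \ref{prop:fixed}, this
gives:

\begin{thm}\label{thm:smith}
For every prime $p\nmid N$ and every $n$,
\[
\dim_{\F_p}H^n(LX;\F_p)\ \ge\ \dim_\Q H^n(\Lambda V^{(p)}).
\]
\end{thm}

\begin{ex}
Let $X$ be a wedge of $r$ copies of $S^3$, each of weight~$1$. The
generators of weight $p$ are dual to the brackets of length $p$ in a free
Lie algebra on $r$ letters. They lie in degree $2p+1$, so
$H^{2p+1}(\Lambda V^{(p)})$ has dimension $(r^p-r)/p$. The dimension of
$H^{2p+1}(LX;\F_p)$ is the number of necklaces of length $p$ in $r$
letters, which is $(r^p-r)/p+r$. So Theorem \ref{thm:smith} is close to
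sharp.
\end{ex}

\section{Weights of homotopy groups}\label{sec:weights}

Theorem \ref{thm:smith} is useful only when $V^{(p)}$ is large. We must
therefore exclude the possibility that nearly all of $V$ lies in weights
having only small prime factors. We assume that $X$ is rationally
hyperbolic, and write $\alpha$ for $\alpha(X)>0$.

Our tool is the Mapping Theorem of F\'elix and Halperin
\cite{FH}, \cite[\S29]{FHT}: if $\Lambda V\to\Lambda W$ is a surjection of
minimal Sullivan algebras, then the category of $\Lambda W$ is at most
that of $\Lambda V$. The latter is at most $m$, and category bounds cup
length. Hence:
\begin{equation}\label{eq:mapping}
\text{every product of $m+1$ classes in $H^{>0}(\Lambda W)$ is zero.}
\end{equation}
The two lemmas below are variants of arguments used in \cite{FH,FHT2} to
study the growth of $\pi_*(X)\oo\Q$. We give proofs, since we need to
keep track of weights.

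\begin{lem}\label{lem:odd}
The upper limit defining $\alpha$ is unchanged if $n$ is restricted to
odd integers.
\end{lem}

\begin{proof}
Let $\beta$ be the upper limit over odd $n$, and suppose that
$\beta<\alpha$. Fix a small $\epsilon>0$. There is a $c\ge1$ such that
$\dim V^i\le c\,e^{(\alpha+\epsilon)i}$ for all $i$, and
$\dim V^i\le c\,e^{(\beta+\epsilon)i}$ for odd $i$. There are also
infinitely many even $n$ with $\dim V^n\ge e^{(\alpha-\epsilon)n}$.

For such an $n$, consider the quotient $\Lambda V^{\ge n}$ of $\Lambda V$
by the generators of degree $<n$. In it, $V^n$ consists of cocycles. By
\eqref{eq:mapping}, the symmetric power $\Lambda^{m+1}V^n$ consists of
coboundaries. Therefore
\[
\frac{e^{(\alpha-\epsilon)(m+1)n}}{(m+1)!}\ \le\
\dim\,(\Lambda V^{\ge n})^{(m+1)n-1}.
\]
The degree $(m+1)n-1$ is odd. A monomial of this degree has at most $m$
factors, and one of them has odd degree $\ge n$. So the right side is at
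most
\[
m\,\bigl((m+1)n\bigr)^m\,c^m\,
e^{(\alpha+\epsilon)(m+1)n-(\alpha-\beta)n}.
\]
Letting $n\to\infty$ gives $\alpha-\beta\le2(m+1)\epsilon$. This is false
for small $\epsilon$.
\end{proof}

\begin{lem}\label{lem:shift}
There are an integer $w_0$ and a finite list $(a_1,b_1),\dots,(a_l,b_l)$
of pairs of positive integers such that, for all odd $n$ and all $w>w_0$,
\[
\dim V^n_w\ \le\ \sum\nolimits_{j=1}^l\dim V^{n+a_j}_{w+b_j}.
\]
\end{lem}

\begin{proof}
Consider surjections $\phi:V\to Y$ of bigraded vector spaces, where $Y$
lies in odd degrees and $\Lambda\phi\circ d=0$. For example, $Y=0$ is
allowed. Each such $\phi$ gives a surjection of minimal algebras
$\Lambda V\to(\Lambda Y,0)$, so $\dim Y\le m$ by \eqref{eq:mapping}.

Choose $\phi$ with $r=\dim Y$ maximal. Let $y_1,\dots,y_r$ be a
homogeneous basis of $Y$, and let $w_0\ge0$ bound the weights of the
$y_i$. For $J\subseteq\{1,\dots,r\}$, let $y_J$ be the corresponding
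monomial, with degree $n_J$ and weight $w_J$.

Suppose that $n$ is odd and $w>w_0$. Let $y$ be a new variable of degree
$n$ and weight $w$. Given a linear form $\lambda$ on $V^n_w$, extend it
by zero to the other bigraded pieces of $V$, and set
\[
\phi_\lambda:V\to Y\oplus\Q y,\qquad
\phi_\lambda(v)=\phi(v)+\lambda(v)\,y.
\]
Since $\phi$ vanishes on $V^n_w$, the map $\phi_\lambda$ is onto whenever
$\lambda\ne0$. Since $y^2=0$ and $\Lambda\phi(dv)=0$, we may write
\[
\Lambda\phi_\lambda(dv)=\sum\nolimits_J c_J(\lambda,v)\,y_J\,y
\qquad(v\in V),
\]
where each $c_J$ is bilinear. We have $c_\emptyset=0$, because $dv$ is
decomposable. For $J\ne\emptyset$, the form $c_J(\lambda,-)$ vanishes on
every bigraded piece of $V$ other than $V^{n+n_J-1}_{w+w_J}$.

If all the forms $c_J(\lambda,-)$ vanished for some $\lambda\ne0$, then
$\phi_\lambda$ would contradict the maximality of $r$. So the dual of
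$V^n_w$ injects into the sum of the duals of the $V^{n+n_J-1}_{w+w_J}$,
for $J\ne\emptyset$. The pairs $(n_J-1,w_J)$ form the required list.
\end{proof}

We also need a theorem of P\'olya \cite{Po}, which is a consequence of
Thue's theorem: for each fixed $b\ge1$, the greatest prime factor of
$w(w+b)$ tends to infinity with $w$.

\begin{prop}\label{prop:primes}
Let $0<\gamma<\alpha$. There are infinitely many primes $p$ such that
$\dim\,(V^{(p)})^n\ge e^{\gamma n}$ for some $n$.
\end{prop}

\begin{proof}
Choose $\gamma'$ with $\gamma<\gamma'<\alpha$. By Lemma
\ref{lem:compare}, at most $Kn$ weights occur in $V^n$. So by Lemma
\ref{lem:odd}, there are infinitely many odd $n$ having a weight $w$ with
$\dim V^n_w\ge e^{\gamma'n}$. These weights tend to infinity, as
$w\ge n/K$. For large $n$, Lemma \ref{lem:shift} provides an index $j$
with
\[
\dim V^{n+a_j}_{w+b_j}\ \ge\ e^{\gamma'n}/l\ \ge\ e^{\gamma(n+a_j)}.
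\]
Hence every prime factor of $w$, and every prime factor of $w+b_j$, has
the stated property. There are only finitely many $b_j$, so by P\'olya's
theorem these primes are unbounded.
\end{proof}

\section{Free loop homology grows exponentially}\label{sec:main}

All elements of positive degree in $\Lambda V^{(p)}$ have degree at least
$p/K$. When $p$ is large, such an algebra can have many generators only
if it has a large cohomology group. This is the last step in the proof of
our main result.

\begin{thm}\label{thm:main}
Let $X$ be a finite simply connected complex which is rationally
hyperbolic and has positive weights, and let $\gamma<\alpha(X)$. Then
there are infinitely many primes $p$ such that
\[
\dim H^n(LX;\F_p)>e^{\gamma n}\qquad\text{for some }n\ge p/K.
\]
Consequently, $\limsup_n\frac1n\log\nu_n(LX)\ge\alpha(X)>0$.
\end{thm}

\begin{proof}
We may assume that $\gamma>0$. Choose $\gamma'$ with
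$\gamma<\gamma'<\alpha(X)$, and then choose $\delta$ so large that
\[
e^{\gamma'}\sum\nolimits_{i\ge\delta}e^{-(\gamma'-\gamma)i}\ \le\ 1/2.
\]
By Proposition \ref{prop:primes}, there are infinitely many primes
$p>K\delta$, not dividing $N$, for which $W=V^{(p)}$ satisfies
$\dim W^j\ge e^{\gamma'j}$ for some $j$. Fix such a $p$ and $j$, and set
$h_i=\dim H^i(\Lambda W)$. Elements of positive degree in $\Lambda W$
have weight $\ge p$. So by Lemma \ref{lem:compare}, $h_i=0$ for
$0<i<p/K$.

Suppose that $h_i\le e^{\gamma i}$ for all $i>0$. Put $t=e^{-\gamma'}$.
By the choice of $\delta$, the sum $h=\sum_{i>0}h_it^{i-1}$ is at most
$1/2$. Now \eqref{eq:bar} and Lemma \ref{lem:basic}(b) give
\[
(\dim W^j)\,t^{j-1}\ \le\ \sum\nolimits_{s\ge1}h^s\ \le\ 1.
\]
This says that $\dim W^j\le e^{\gamma'(j-1)}$, a contradiction. Hence
$h_n>e^{\gamma n}$ for some $n\ge p/K$, and the first assertion follows
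from Theorem \ref{thm:smith}.

These degrees $n$ tend to infinity with $p$. The second assertion follows
because $\dim H^n(LX;\F_p)\le\nu_n(LX)+\nu_{n-1}(LX)$, by universal
coefficients.
\end{proof}

\begin{cor}
Let $X$ be as in Theorem \ref{thm:main}. If $H_*(LX;\Z)$ has $p$-torsion
for only finitely many primes $p$, then
\[
\limsup\nolimits_n\tfrac1n\log\dim H^n(LX;\Q)\ \ge\ \alpha(X).
\]
\end{cor}

\begin{proof}
For large $p$, the Betti numbers of $LX$ over $\F_p$ and $\Q$ agree.
\end{proof}

\section{Closed geodesics}\label{sec:geod}

Let $M$ be a closed simply connected Riemannian manifold. Write
$\mathcal N(T)$ for the number of geometrically distinct closed geodesics
of length at most $T$. The metric is \emph{bumpy} if all closed
geodesics, including the iterated ones, are nondegenerate. Bumpy metrics
are $C^\infty$-generic \cite{Ab,An}.

We recall Gromov's argument \cite{Gr}, \cite{BZ}. Let $L^{\le T}M$ be the
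space of loops whose energy $\int_0^1|c'|^2$ is at most $T^2$. Gromov's
theorem says that there is a constant $C$ such that
\[
H_n(L^{\le Cn}M;\Z)\to H_n(LM;\Z)
\]
is onto for every $n\ge1$.

Suppose that the metric is bumpy, and let $\ell$ be the length of a
shortest closed geodesic. Counting iterates and both orientations, there
are at most $2\mathcal N(T)T/\ell$ critical circles in $L^{\le T}M$. By
Morse--Bott theory, $L^{\le T}M$ is obtained from $M$, up to homotopy, by
attaching one disc bundle for each critical circle. Each such bundle
contributes two cells. If $M$ has a cell structure with $c_M$ cells, it
follows that
\begin{equation}\label{eq:morse}
\nu_n(LM)\ \le\ c_M+4\,\mathcal N(Cn)\,Cn/\ell .
\end{equation}
Theorem \ref{thm:main} now yields:

\begin{thm}\label{thm:geodesics}
Let $M$ be a closed simply connected manifold which is rationally
hyperbolic and formal (or has positive weights). For every bumpy metric
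on $M$,
\[
\limsup\nolimits_{T\to\infty}\ \tfrac1T\log\mathcal N(T)\ \ge\
\alpha(M)/C\ >\ 0.
\]
\end{thm}

\begin{cor}
Let $M$ be a closed, simply connected, rationally hyperbolic manifold. If
$M$ admits a K\"ahler structure, or if $\dim M\le6$, then the number of
closed geodesics of every bumpy metric on $M$ has a positive exponential
growth rate.
\end{cor}

\begin{proof}
These manifolds are formal, by \cite{DGMS} and \cite{NM} respectively.
\end{proof}

\section{Rational coefficients}\label{sec:rational}

For many formal spaces, the weight grading also gives Vigu\'e-Poirrier's
conjecture in its original form. The argument is an Euler characteristic
count of the kind used by Igusa \cite{Ig} for graded algebras. We make no
claim of novelty for the method.

Let $X$ be a finite simply connected complex with rational Betti numbers
$b_i$, and write
\[
P(t)=\sum(-1)^ib_it^i=\prod\nolimits_j(1-\beta_jt).
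\]
The $\beta_j$ are nonzero algebraic integers. By Kronecker's theorem,
some $|\beta_j|>1$ unless $P$ is, up to sign, a product of cyclotomic
polynomials.

\begin{prop}\label{prop:rational}
Suppose that $X$ is formal and that $R=\max|\beta_j|>1$. Then there is a
$c>0$ such that, for all large $n$,
\[
\sum\nolimits_{i\le n}\dim H^i(LX;\Q)\ \ge\ c\,R^n/n^2.
\]
\end{prop}

\begin{proof}
Let $H=H^*(X;\Q)$, with weight equal to degree. By formality and
\cite{Jo}, $H^*(LX;\Q)$ is the Hochschild homology of $H$. Write $HH_w$
and $HC_w$ for the weight $w$ parts of Hochschild and cyclic homology,
where $w>0$. The space $HH_w$ lies in total degrees $\le w$.

Set $U=\bar H[1]$. Then $HC_w$ is computed by the weight $w$ part of the
reduced Connes complex $\bigoplus_{s\ge1}(U^{\oo s})_{\Z/s}$; see
\cite[\S2.2]{Lo}. Only lengths $s\le w$ occur, so Connes' exact sequence
gives $\dim HC_w\le w\dim HH_w$.

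The Euler characteristic of $U$, weight by weight, is the series
$u(t)=1-P(t)$. An element of order $k$ in $\Z/s$ has supertrace
$u(t^k)^{s/k}$ on $U^{\oo s}$, and there are $\varphi(k)$ such elements.
Averaging over $\Z/s$ and summing over $s$, we find that the Euler
characteristic of the Connes complex is
\[
-\sum\nolimits_{k\ge1}\frac{\varphi(k)}{k}\log P(t^k).
\]
The coefficient of $t^w$ is $\frac1w\sum_{k\mid w}\varphi(k)\,
\sigma_{w/k}$, where $\sigma_i=\sum_j\beta_j^i$. The terms with $k>1$
contribute $O(R^{w/2})$ to this coefficient.

The Vandermonde matrix of the distinct $\beta_j$ is invertible. Hence
there is a $c'>0$ such that any $\deg P$ consecutive positive integers
include a $w$ with $|\sigma_w|\ge c'R^w$. For large such $w$, we get
$\dim HH_w\ge c'R^w/2w^2$. Now choose such a $w$ with
$n-\deg P<w\le n$.
\end{proof}

\begin{rem}
For a closed manifold satisfying the hypotheses of Proposition
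\ref{prop:rational}, \eqref{eq:morse} gives an exponential lower bound
for $\mathcal N(T)$ for all large $T$. Euler characteristics cannot
detect hyperbolicity in general, however. The hyperbolic space
$S^2\vee S^2\vee S^4$ has the same Betti numbers as $S^2\times S^2$.
Theorem \ref{thm:main} places no condition on the Betti numbers.
\end{rem}

\appendix
\section{Models modulo almost all primes}\label{sec:spread}

The following fact is well known in spirit. We use the notation of
Section \ref{sec:p}, and refer to \cite{Ke} for $A_\infty$-algebras.
Weights are ignored here.

\begin{lem}\label{lem:spread}
After replacing $N$ by a multiple, the dg algebras $A_N\oo\F_p$ and
$C^*(X;\F_p)$ are quasi-isomorphic for every prime $p\nmid N$.
\end{lem}

\begin{proof}
We may assume that $X$ is a finite ordered simplicial complex with a base
vertex. Simplicial and singular cochains are quasi-isomorphic dg algebras
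over every coefficient ring, so we may use simplicial cochains. Let $E$
be the nonunital dg algebra of cochains with coefficients in $\Z[1/N]$
which vanish on the base vertex. Let $E'$ be the augmentation ideal of
$A_N$. Both are free of finite rank.

Enlarge $N$ so that $H=H^*(E)$ and $H'=H^*(E')$ are free. Then $E$ and
$E'$ admit deformation retractions onto $H$ and $H'$. Homotopy transfer
gives minimal $A_\infty$-structures on $H$ and $H'$, with
$A_\infty$-quasi-isomorphisms to $E$ and $E'$. These remain
quasi-isomorphisms after any change of coefficients.

The polynomial forms on $X$ and the rational cochains on $X$ are
naturally quasi-isomorphic dg algebras \cite[\S10]{FHT}. So $E\oo\Q$ and
$E'\oo\Q$ are quasi-isomorphic, and there is an $A_\infty$-isomorphism
with components
\[
f_s:(H\oo\Q)^{\oo s}\to H'\oo\Q
\]
of degree $1-s$. Both $H$ and $H'$ lie in degrees between $2$ and $m$.
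The image of $f_s$ lies in degrees $\ge s+1$, so $f_s=0$ for $s\ge m$.
After enlarging $N$ again, all the $f_s$ and the inverse of $f_1$ are
therefore defined over $\Z[1/N]$.

Reducing modulo $p$, we see that $E\oo\F_p$ and $E'\oo\F_p$ are
$A_\infty$-quasi-isomorphic. Over a field, this implies that they are
joined by a chain of quasi-isomorphisms of dg algebras. It remains to
adjoin units.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab}
R. Abraham, Bumpy metrics,
pp. 1--3 in {\it Global Analysis}, Proc. Sympos. Pure Math. 14, AMS, 1970.

\bibitem{An}
D. Anosov, On generic properties of closed geodesics,
{\em Izv. Akad. Nauk SSSR Ser. Mat.} 46 (1982), 675--709.

\bibitem{BZ}
W. Ballmann and W. Ziller,
On the number of closed geodesics on a compact Riemannian manifold,
{\em Duke Math. J.} 49 (1982), 629--632.

\bibitem{BMSS}
R. Body, M. Mimura, H. Shiga and D. Sullivan,
$p$-universal spaces and rational homotopy types,
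{\em Comment. Math. Helv.} 73 (1998), 427--442.

\bibitem{Co}
G. Contreras,
Geodesic flows with positive topological entropy, twist maps and
hyperbolicity, {\em Annals of Math.} 172 (2010), 761--808.

\bibitem{DW}
B. Dayton and C. Weibel,
Module structures on the Hochschild and cyclic homology of graded rings,
pp. 63--90 in {\it Algebraic $K$-theory and Algebraic Topology},
NATO ASI Series C 407, Kluwer, 1993.

\bibitem{DGMS}
P. Deligne, P. Griffiths, J. Morgan and D. Sullivan,
Real homotopy theory of K\"ahler manifolds,
{\em Invent. Math.} 29 (1975), 245--274.

\bibitem{FH}
Y. F\'elix and S. Halperin,
Rational LS category and its applications,
{\em Trans. AMS} 273 (1982), 1--38.

\bibitem{FHT}
Y. F\'elix, S. Halperin and J.-C. Thomas,
{\it Rational Homotopy Theory}, Grad. Texts in Math. 205, Springer, 2001.

\bibitem{FHT2}
Y. F\'elix, S. Halperin and J.-C. Thomas,
Exponential growth and an asymptotic formula for the ranks of homotopy
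groups of a finite 1-connected complex,
{\em Annals of Math.} 170 (2009), 443--464.

\bibitem{FHT3}
Y. F\'elix, S. Halperin and J.-C. Thomas,
On the growth of the homology of a free loop space,
{\em Pure Appl. Math. Q.} 9 (2013), 167--187;
part II, {\em Ann. Inst. Fourier} 67 (2017).

\bibitem{Gr}
M. Gromov, Homotopical effects of dilatation,
{\em J. Differential Geom.} 13 (1978), 303--310.

\bibitem{GHV}
K. Grove, S. Halperin and M. Vigu\'e-Poirrier,
The rational homotopy theory of certain path spaces with applications to
geodesics, {\em Acta Math.} 140 (1978), 277--303.

\bibitem{HW}
C. Haesemeyer and C. Weibel,
Module structure of the $K$-theory of polynomial-like rings,
arXiv preprint, September 2022.

\bibitem{HS}
S. Halperin and J. Stasheff, Obstructions to homotopy equivalences,
{\em Adv. Math.} 32 (1979), 233--279.

\bibitem{HT}
R. Huang and S. Theriault,
Exponential growth in the rational homology of free loop spaces and in
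torsion homotopy groups, arXiv preprint, 2021.

\bibitem{Ig}
K. Igusa, Cyclic homology and the determinant of the Cartan matrix,
{\em J. Pure Appl. Algebra} 83 (1992), 101--119.

\bibitem{Jo}
J. D. S. Jones, Cyclic homology and equivariant homology,
{\em Invent. Math.} 87 (1987), 403--423.

\bibitem{Ke}
B. Keller, Introduction to $A$-infinity algebras and modules,
{\em Homology Homotopy Appl.} 3 (2001), 1--35.

\bibitem{La1}
P. Lambrechts,
The Betti numbers of the free loop space of a connected sum,
{\em J. London Math. Soc.} 64 (2001), 205--228.

\bibitem{La2}
P. Lambrechts,
On the Betti numbers of the free loop space of a coformal space,
{\em J. Pure Appl. Algebra} 161 (2001), 177--192.

\bibitem{Lo}
J.-L. Loday, {\it Cyclic Homology}, Grundlehren 301, Springer, 1992.

\bibitem{NM}
J. Neisendorfer and T. Miller, Formal and coformal spaces,
{\em Illinois J. Math.} 22 (1978), 565--580.

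\bibitem{Po}
G. P\'olya, Zur arithmetischen Untersuchung der Polynome,
{\em Math. Z.} 1 (1918), 143--148.

\bibitem{VP}
M. Vigu\'e-Poirrier,
Homotopie rationnelle et croissance du nombre de g\'eod\'esiques
ferm\'ees, {\em Ann. Sci. \'Ecole Norm. Sup.} 17 (1984), 413--431.

\end{thebibliography}
\end{document}
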